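# The Shapovalov determinant of the even spin $\mathcal W_\infty$-algebra and the complete list of its truncation curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Creutzig, Kovalchuk and Linshaw found the curves along which the universal even spin algebra $\mathcal W^{\rm ev}(c,\lambda)$ truncates to the orthogonal generalized parafermion algebras $\mathcal D^k(n)$. We determine all truncation curves of $\mathcal W^{\rm ev}(c,\lambda)$, together with their multiplicities in the Shapovalov determinant of every weight. This proves the completeness conjecture of Procházka and of Creutzig–Linshaw. We also prove Linshaw's conjecture that the Heisenberg orbifold $\mathcal H(N)^{O(N)}$ is of type $\mathcal W(2,4,\dots,N^2+3N)$. For $N=2n$, this orbifold is the member $k=\infty$ of the family $\mathcal D^k(n)$.

## 1. Known results and new results

Kanade and Linshaw [KL] constructed a vertex algebra $\mathcal W^{\rm ev}(c,\lambda)$ over $\mathbb C[c,\lambda]$. It is generated by a Virasoro field $L$ and a primary field $W^4$, and is freely generated of type $\mathcal W(2,4,6,\dots)$. Its character is therefore
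$$\chi(q)=\prod_{i\ge1}\prod_{j\ge 2i}(1-q^j)^{-1}.$$
Let $\Delta_w(c,\lambda)$ be the Gram determinant of its invariant bilinear form in weight $w$. A specialization is simple exactly when no $\Delta_w$ vanishes there.

Put
$$E=\{0,\ 1,\ \tfrac12,\ -24,\ -\tfrac{22}5\}.$$
For $c\in E$ the simple quotient does not depend on $\lambda$ [KL, Theorem 8.1]. By a *truncation curve* we mean an irreducible component of some $\{\Delta_w=0\}$ other than these five degenerate lines.

### Previously known

- [KL] found the truncation curves of $\mathcal W^\ell(\mathfrak{so}_{2n+1})$ and $\mathcal W^\ell(\mathfrak{so}_{2n})^{\mathbb Z_2}$.
- The main theorem of [CKL] gives the curve of $\mathcal D^k(n)=\mathrm{Com}(V^k(\mathfrak{so}_{2n}),V^k(\mathfrak{so}_{2n+1}))^{\mathbb Z_2}$.
- Creutzig and Linshaw [CL2] extended this to eight two-index families of cosets $\mathcal C^\psi_{iX}(n,m)$, the orthosymplectic $Y$-algebras of Gaiotto and Rapčák. They conjectured that these account for all truncations.
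- Procházka [P] had conjectured a complete list of curves, and the weights of their first singular vectors, from computations up to weight 12.
- Linshaw [L1] conjectured that $\mathcal H(N)^{O(N)}$ is of type $\mathcal W(2,4,\dots,N^2+3N)$. This was known for $N=1$ [DN] and for $N\le6$ [L1, L2].

To my knowledge, the completeness conjecture and Linshaw's conjecture have both remained open, and no general formula for $\Delta_w$ was known.

### New results

We use Procházka's symmetric coordinates; his $\mu_i$ is our $1/h_i$. For $h_1+h_2+h_3=0$, put $s=h_1h_2+h_1h_3+h_2h_3$ and define $\Phi(h)=(c,\lambda)$ by
$$c=\frac12\prod_{i=1}^3\Big(1+\frac1{h_i}\Big),\qquad \lambda=\frac{c-46+(19c-34)s}{7(c-1)(5c+22)(1+7s)}.\tag{1}$$

Let $\{a,b\}$ be an unordered pair of nonnegative integers, possibly equal, with $\max(a,b)\ge2$. Let $\Gamma_{a,b}$ be the closure of the image under $\Phi$ of the line
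$$\ell_{a,b}:\quad ah_1+bh_3=1,$$
and let $P_{a,b}(c,\lambda)$ be its irreducible equation. We always order the pair so that
$$a>0,\qquad\text{and } a \text{ is odd or } b \text{ is even}.\tag{2}$$

For a partition $\nu$, let
$$S_\nu=s_\nu(1,q,q^2,\dots)=\frac{q^{\sum_i(i-1)\nu_i}}{\prod_{\square\in\nu}(1-q^{\mathrm{hook}(\square)})}.$$
Writing partitions in Frobenius notation, define
$$\begin{aligned}M_{a,b}(q)={}&\sum_{0\le x<y}(-1)^{x+y+1}q^{(a+1)(b+1+x+y)}\,S_{(b+y,\,b+x\,|\,y,\,x)}\\&+\varepsilon\sum_{y\ge0}(-1)^yq^{(a+1)(b+1+2y)/2}\,S_{(b+y\,|\,y)},\end{aligned}\tag{3}$$
where $\varepsilon=1$ if $a$ and $b$ are both odd, and $\varepsilon=0$ otherwise.

**Theorem A.** *For every $w$,*
$$\Delta_w=u_w(c)\prod_{\{a,b\}}P_{a,b}^{\,m_w(a,b)},\qquad \sum_w m_w(a,b)\,q^w=\chi(q)\,M_{a,b}(q),$$
*where $u_w$ is a nonzero polynomial whose roots lie in $E$.*

The factor $u_w$ depends on the normalization of $W^4$, and we do not compute it. The lowest term of (3) is $q^{w(a,b)}$, where
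$$w(a,b)=\begin{cases}(a+1)(b+1)/2&\text{if $a$ and $b$ are odd},\\ (a+2)(b+2)&\text{otherwise.}\end{cases}$$
This gives the following consequence.

**Corollary.** *The truncation curves are exactly the curves $\Gamma_{a,b}$. For complex $c,\lambda$ with $c\notin E$, the algebra $\mathcal W^{\rm ev}(c,\lambda)$ is simple if and only if $(c,\lambda)$ lies on none of them. Otherwise its maximal ideal begins in weight*
$$\min\{w(a,b):(c,\lambda)\in\Gamma_{a,b}\}.$$

In the coordinates (1), the curves computed in [CL2] for $\mathcal C^\psi_{1C}(n,m)$, $\mathcal C^\psi_{1O}(n,m)$ and $\mathcal C^\psi_{2B}(n,m)$ belong to the pairs $\{2m+1,2n+1\}$, $\{2m+1,2n\}$ and $\{2m,2n\}$, respectively. These exhaust all pairs, so the Corollary proves the completeness conjecture. The curve of $\mathcal D^k(n)$ is $\Gamma_{2n-1,2n}$. The proof of Theorem A does not use [CL2].

**Theorem B.** *For every $N\ge1$, the algebra $\mathcal H(N)^{O(N)}$ is of type $\mathcal W(2,4,\dots,N^2+3N)$.*

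Theorem B gives the generic type $\mathcal W(2,4,\dots,4n^2+6n)$ of $\mathcal D^k(n)$ conjectured in [CKL, Lemma 3.1]. That generic statement can also be deduced from the trialities of [CL2]. The new content is the statement at the special point $k=\infty$, which the generic result does not imply.

To prove Theorem A, we intersect an unknown truncation curve with the curves of $\mathcal W^\ell(\mathfrak{so}_{2n})$ for large $n$. The symmetry of (1) moves the intersection points into the range where the coset construction applies. There, a degeneracy of the form must come from a singular vector of an affine vertex algebra, and these can be located.

## 2. Preliminaries

### Coordinates

Let $U=\{(c,\lambda):c\notin E\}$. For $c\notin E$, the second formula in (1) is an invertible Möbius transformation of $s$, because
$$(19c-34)-7(c-46)=12(c+24).$$
So $(c,s)$, with $s\in\mathbb P^1\setminus\{-1/7\}$, are coordinates on $U$.

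The first formula in (1) says $h_1h_2h_3=(1+s)/(2c-1)$. Put $U^\circ=U\setminus\{s=-1,\infty\}$. Then
$$\Phi:\widetilde U\longrightarrow U^\circ$$
is the quotient by the symmetric group $\mathfrak S_3$ of an open subset $\widetilde U$ of the plane $\sum h_i=0$. No $h_i$ vanishes on $\widetilde U$, and $\Phi$ is étale off the lines $h_i=h_j$.

Every nonzero integral linear form in the $h_i$ is $\mathfrak S_3$-conjugate to $ah_1+bh_3$ for a unique unordered pair $a,b\ge0$. On $\ell_{1,0}$ we have $c=1$, and on $\ell_{1,1}$ we have $c=0$. If $\max(a,b)\ge2$, then $c$ has a pole on $\ell_{a,b}$, so it is nonconstant. Thus the $\Gamma_{a,b}$ are distinct curves meeting $U^\circ$.

### Results used

Let $\mathfrak g=\mathfrak{so}_{2n}$ with $n\ge5$. It has roots $\pm\epsilon_i\pm\epsilon_j$, root lattice $Q$, Weyl group $\mathsf W$, Weyl vector $\rho=(n-1,\dots,1,0)$, and $h^\vee=2n-2$. For an integral weight $\nu$, let $\chi_\nu$ be given by Weyl's character formula, so that it is alternating in $\nu+\rho$.

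**(F1)** The $W^4W^4$ operator product of [KL, §3] shows that, on $U$, $\Delta_4$ is a unit times
$$49\lambda^2(c-1)(c-25)-1.$$
This irreducible polynomial is $P_{3,1}$. Indeed, on $\ell_{3,1}$, with $y=h_2/h_1$, formula (1) gives
$$c-1=-\frac{3(y-1)^2}{y(y+1)},\qquad c-25=-\frac{3(3y+1)^2}{y(y+1)},\qquad 7(c-1)\lambda=\frac{1-y}{3y+1}.$$

**(F2)** [CKL, Theorem 3.3; KL, Theorem 6.3 and (B.1)]. Over the field of rational functions in the level, the following are quotients of $\mathcal W^{\rm ev}(\Phi(h))$:
$$\mathcal D^k(n),\qquad h=\frac{(k+2n-1,\ -k-2n+2,\ -1)}{1-k};$$
$$\mathcal W^\ell(\mathfrak g)^{\mathbb Z_2}\ \text{ with }\ \ell+h^\vee=\frac{\kappa}{\kappa+1},\qquad h=h^{(n)}(\kappa):=\frac{(\kappa,\,-\kappa-1,\,1)}{2n-1}.$$

To compare with the polynomials $p_n,q_n,r_n$ of [CKL], put $D=(k+2n-2)(k+2n-1)$. Then $s=-(D+1)/(k-1)^2$, and
$$(k-2)(k+n-1)(2n-1)=(c-1)D,\qquad r_n=(5c+22)D,$$
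$$q_n=-(k-1)^2(1+7s),\qquad p_n=-(k-1)^2D\,\big(c-46+(19c-34)s\big).$$
The second parametrization is obtained from the first by the level-rank substitution in the proof of [CKL, Theorem 3.3].

In weights below $n$, the algebra $\mathcal W^\ell(\mathfrak g)$ equals its orbifold and has character $\chi$. The character of $\mathcal D^k(n)$ also agrees with $\chi$ there. Hence the maps from $\mathcal W^{\rm ev}$ to $\mathcal D^k(n)$ and to $\mathcal W^\ell(\mathfrak g)$ are bijective in weights below $n$.

**(F3)** [ACL, Main Theorem 2 and §2]. Let $\kappa=k+h^\vee\notin\mathbb Q_{\le0}$. Then
$$C_\kappa:=(V^k(\mathfrak g)\otimes L_1(\mathfrak g))^{\mathfrak g[z]}\cong\mathcal W^\ell(\mathfrak g),\qquad \ell+h^\vee=\frac\kappa{\kappa+1}.$$
The same holds over $\mathbb C(\kappa)$. The space $C_\kappa$ is the generalized kernel of the diagonal Sugawara operator $T=L_0^{\rm diag}$. The coset over the ring of rational functions regular off $\mathbb Q_{\le0}$ is free and specializes to $C_\kappa$.

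**(F4)** The vacuum determinant formula of Gorelik and Kac [GK] says that, for $\kappa=k+h^\vee\ne0$, the Jantzen filtration $J^i$ of $V^k(\mathfrak g)$ satisfies
$$\sum_{i\ge1}\operatorname{ch}J^i=\operatorname{ch}V^k(\mathfrak g)\sum_{(m,r,\alpha)}q^{mr}\chi_{r\alpha}.$$
The sum is over integers $m,r\ge1$ and roots $\alpha$ with
$$m\kappa=r+(\rho,\alpha).\tag{4}$$

**(F5)** See [FB, Chapter 15] and [ACL]. At noncritical level, the Miura map embeds $\mathcal W^\ell(\mathfrak g)$ in the Heisenberg algebra $\mathcal H(n)$. Its image is killed by the screening operators $\int e^{-\alpha_i/\sqrt{\ell+h^\vee}}$. Discarding all monomials that contain derivatives gives an isomorphism
$$\sigma:\mathcal W^\ell(\mathfrak g)/C_2(\mathcal W^\ell(\mathfrak g))\longrightarrow\mathbb C[x_1,\dots,x_n]^{\mathsf W}.$$

**(F6)** See [CL1, Theorem 6.10] and [CKL, §3]. With $k=t^{-2}$, the family $\mathcal D^k(n)$ extends freely over $t=0$, with fibre $\mathcal H(2n)^{O(2n)}$. This fibre is simple and is generated in weights 2 and 4.

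## 3. Comparing determinants

Let $\mathcal O=\mathbb C[[t]]$ and $F=\mathbb C((t))$. Let $A$ be a conformal vertex algebra over $\mathcal O$ whose weight spaces $A[w]$ are free of finite rank. Write $d_w(A)$ for the $t$-adic order of its Gram determinant in weight $w$, the form being normalized by $\langle\mathbf 1,\mathbf 1\rangle=1$.

**Lemma 1.** *Let $w\ge4$ and $c,\lambda\in\mathcal O$, with $c(0)\notin E$. Let $\pi:\mathcal W^{\rm ev}(c,\lambda)\otimes F\to A\otimes F$ be a conformal homomorphism that is bijective in weights at most $w$. Assume:*

1. *the weight $w$ space of $A/tA$ lies in the subalgebra generated by weights at most $4$;*
2. *$d_4(A)=\operatorname{ord}_t\Delta_4(c,\lambda)<\infty$.*

*Then $d_w(A)=\operatorname{ord}_t\Delta_w(c,\lambda)$.*

*Proof.* Up to nonzero constants, the Virasoro Gram determinants in weights $2,3,4$ are $c$, $c$ and $c^2(5c+22)$. These are units. Hence $A[2]=\mathcal OL$ and $A[3]=\mathcal O\partial L$, and $A[4]$ is the orthogonal sum of its Virasoro part and a summand $\mathcal OW$.

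Since $\pi$ preserves the forms, $\pi(W^4)=fW$ for some $f\in F$. Assumption 2 forces $f$ to be a unit of $\mathcal O$. So $\pi$ maps the $\mathcal O$-form of $\mathcal W^{\rm ev}$ onto the subalgebra of $A$ generated by weights at most 4. By assumption 1 and Nakayama's lemma, $\pi$ is an isometry of $\mathcal O$-lattices in weight $w$. ∎

**Lemma 2.** *At every noncritical level, the subalgebra of $\mathcal W^\ell(\mathfrak g)$ generated by weights at most $4$ contains all weight spaces of weight below $n$.*

*Proof.* This is a form of the Poisson argument used in [CKL]. For homogeneous $u,v$, only single Wick contractions of derivative-free terms contribute to $\sigma(u_{(1)}v)$. In orthonormal coordinates,
$$\sigma(u_{(1)}v)=\sum_i\frac{\partial\sigma(u)}{\partial x_i}\frac{\partial\sigma(v)}{\partial x_i}.$$
This operation sends the pair of power sums $(p_4,p_{2j})$ to $8j\,p_{2j+2}$. So the subalgebra contains lifts of all the $p_{2j}$. By (F5), these lifts and a lift of $x_1\cdots x_n$ strongly generate $\mathcal W^\ell(\mathfrak g)$. The last generator has weight $n$. ∎

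## 4. The determinant of the coset

Fix $\kappa\notin\mathbb Q_{\le0}$. Let $C$ be the coset of (F3) over $\mathcal O$, at shifted level $\kappa+t$.

Write $(q)_\infty=\prod_{j\ge1}(1-q^j)$. We have $\operatorname{ch}L_1(\mathfrak g)=(q)_\infty^{-n}\sum_{\beta\in Q}e^\beta q^{(\beta,\beta)/2}$. By Weyl's character and denominator formulas, the multiplicity of $\chi_0$ in $\chi_\nu\operatorname{ch}L_1(\mathfrak g)$ is
$$\Theta_\nu=\frac{q^{(\nu,\nu)/2}}{(q)_\infty^n}\prod_{\beta>0}\big(1-q^{(\nu+\rho,\beta)}\big).$$
This is a power series in $q$, alternating in $\nu+\rho$. In particular, $\Theta_0$ is the character of $\mathcal W^\ell(\mathfrak g)$.

**Proposition 3.** *With the sum taken over the solutions of (4),*
$$\sum_w d_w(C)\,q^w=\sum_{(m,r,\alpha)}q^{mr}\,\Theta_{r\alpha}.$$
*Moreover, $d_w(C)=0$ if the form on $V^k(\mathfrak g)$ is nondegenerate in all weights at most $w$.*

*Proof.* Let $B$ be $V^{k+t}(\mathfrak g)\otimes L_1(\mathfrak g)$ over $\mathcal O$. By (F3) and the Fitting decomposition of $T$ on each weight space, $B=C\oplus C'$, where $T$ is zero on $C$ and invertible on $C'$. The sum is orthogonal because $T$ is self-adjoint. The form of $B$ restricts to that of $C$, because $L_0^{\rm diag}$ and $L_1^{\rm diag}$ kill $C$.

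The form on $L_1(\mathfrak g)$ is nondegenerate, so the Jantzen filtration of $B/tB$ is $J^i\otimes L_1(\mathfrak g)$. Write $X_{[0]}$ for the generalized kernel of $T$ on a module $X$. Then
$$d_w(C)=\sum_{i\ge1}\dim\,(J^i\otimes L_1(\mathfrak g))_{[0]}[w].\tag{5}$$
This proves the last assertion.

Now let $X$ be a nonnegatively graded $\widehat{\mathfrak g}$-module of level $k+1$ with finite-dimensional graded pieces. We claim that the graded dimension of $X_{[0]}$ is the multiplicity of $\chi_0$ in $\operatorname{ch}X/\operatorname{ch}V^k(\mathfrak g)$.

Both quantities are additive in exact sequences. Up to any given degree, the class of $X$ is an integral combination of classes of degree-shifted Weyl modules. So it suffices to treat the Weyl module of a dominant weight $\nu$. There $T$ has eigenvalues
$$\frac{(\nu,\nu+2\rho)}{2(\kappa+1)}+j,\qquad j\in\mathbb Z_{\ge0}.$$
Since $\kappa+1\notin\mathbb Q_{\le0}$, such an eigenvalue vanishes only for $\nu=0$ and $j=0$. This proves the claim.

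Applying the claim to (5) and using (F4) gives the formula. ∎

**Lemma 4.** *Let $n>4w^2$ and $\kappa=k+h^\vee\neq0$. Suppose the form on $V^k(\mathfrak{so}_{2n})$ is degenerate in some weight at most $w$. Then*
$$m\kappa=2n-1+e$$
*for some integers $m,e$ with $1\le m\le4w$ and $|e|<2w$.*

*Proof.* The radical contains a singular vector of some conformal weight $j$, with $1\le j\le w$. Its $\mathfrak g$-weight $\nu$ is dominant and is a sum of at most $w$ roots. So $\nu$ is a partition of size at most $2w$.

The Sugawara formula gives $2\kappa j=(\nu,\nu+2\rho)$. Hence $\nu\ne0$, and $\kappa$ is rational with
$$\kappa\ge\frac{2n-1}{2w}>4w.\tag{6}$$
Let $p$ be the numerator of $\kappa$ in lowest terms, so $p>4w$.

The Kac–Kazhdan linkage principle [KK] gives $\nu+\rho\in\mathsf W\rho+pQ$. Thus the multisets $\{\pm(\nu_i+n-i)\}$ and $\{\pm(n-i)\}$ agree modulo $p$.

Cancel the entries common to $\nu+\rho$ and $\rho$. The remaining entries of $\nu+\rho$ lie in $[n,n+2w-1]$, and there is at least one. The remaining entries of $\rho$ lie in $[n-2w,n-1]$. So $x\equiv\pm y\pmod p$ for some $x$ in the first interval and some $y$ in the second.

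Since $0<x-y<4w<p$, we must have $p\mid x+y$. Write $x+y=2n-1+e$, so that $|e|<2w$. Then $m=(x+y)/\kappa$ is a positive integer, and $m\le4w$ by (6). ∎

## 5. Proof of Theorem A

For $w<4$, the determinant $\Delta_w$ is a constant or a constant multiple of $c$, and the theorem holds. Fix $w\ge4$.

### Step 1. $\Delta_w$ does not vanish identically on $s=-1$ or on $s=\infty$

As $c\to\infty$ along these two curves, $49\lambda^2(c-1)(c-25)$ tends to $9/25$ and $361/1225$, respectively. By (F1), $\Delta_4\neq0$ on both curves for large $c$. Take $n>w$ large.

For $s=-1$, apply Lemma 1 to $\mathcal D^k(n)$ with $k=t^{-2}$. At $t=0$ we have $(c,s)=(2n,-1)$. By (F2) and (F6), the hypotheses hold and $d_w=0$. So $\Delta_w\ne0$ at this point.

For $s=\infty$, use $\mathcal W^\ell(\mathfrak g)$ with $\ell+h^\vee=1+t$. At $t=0$ we have $(c,s)=(n,\infty)$, and the screening operators are the Chevalley generators $f_i$ acting on the lattice algebra $L_1(\mathfrak g)$. The special fibre therefore embeds in $L_1(\mathfrak g)^{\mathfrak g}$. Both have character $\Theta_0$, so they are equal, as is well known. The form on $L_1(\mathfrak g)^{\mathfrak g}$ is nondegenerate. Lemmas 1 and 2 give $\Delta_w\ne0$ at this point.

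### Step 2. Every component of $\{\Delta_w=0\}$ meeting $U$ is some $\Gamma_{a,b}$

Let $Z$ be such a component. We may assume $Z\ne\Gamma_{3,1}$. By Step 1, $Z$ meets $U^\circ$. Choose an irreducible curve $\widetilde Z\subset\widetilde U$ lying over $Z$, and let $X$ be its smooth projective model.

The $h_i$ are nonzero meromorphic functions on $X$, not all constant. Choose $P\in X$ at which one of them vanishes. Since $\Phi$ is symmetric, we may permute the coordinates so that
$$|h_1/h_3|(P)\ge1,\qquad |h_2/h_3|(P)\ge1,$$
where the value $\infty$ is allowed. Then $h_3(P)=0$. Put $\kappa=h_1/h_3$. As $h_2/h_3=-1-\kappa$, the two inequalities imply $\kappa(P)\notin[-1,0]$.

The function $h_3$ is nonconstant, hence open near $P$. So for all large $n$ there are points $P_n$, tending to $P$, with $h_3(P_n)=1/(2n-1)$. For large $n$ they give distinct points $h^{(n)}(\kappa_n)\in\widetilde Z$ at which $\Delta_4\circ\Phi\ne0$, and $\kappa_n\notin[-1,0]$.

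Interchanging $h_1$ and $h_2$ replaces $\kappa$ by $-1-\kappa$. We may therefore assume that $\kappa_n\notin\mathbb Q_{\le0}$ for infinitely many $n$. Consider such an $n>4w^2$.

Suppose the form on $V^{\kappa_n-h^\vee}(\mathfrak{so}_{2n})$ were nondegenerate in all weights at most $w$. Proposition 3 would give $d_4(C)=d_w(C)=0$. By (F2), (F3) and Lemma 2, Lemma 1 would then apply and give $\Delta_w(\Phi(h^{(n)}(\kappa_n)))\ne0$. This contradicts $h^{(n)}(\kappa_n)\in\widetilde Z$.

Lemma 4 now shows that $h^{(n)}(\kappa_n)$ lies on one of the finitely many lines
$$mh_1-eh_3=1,\qquad 1\le m\le4w,\quad |e|<2w.$$
One of these lines contains infinitely many points of $\widetilde Z$, and hence contains $\widetilde Z$. By Section 2, $Z=\Gamma_{a,b}$ for some pair $\{a,b\}$.

This proves that $\Delta_w$ has the stated factorization for some exponents $m_w(a,b)$.

### Step 3. The exponents

Fix $(a,b)$ satisfying (2). There are infinitely many $n$ with $2n\equiv b+2\pmod a$. For these $n$, the fraction
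$$\kappa=\frac{2n-1-b}{a}$$
is in lowest terms. Take such an $n$, large compared with $a,b,w$.

The point $h^{(n)}(\kappa)$ lies in $\ell_{a,b}\cap\widetilde U$ and on no other component of the zero set of $(\Delta_4\Delta_w)\circ\Phi$. The path $h^{(n)}(\kappa+t)$ is transverse to $\ell_{a,b}$, since $a\neq0$. Also, $\Phi$ is étale at the generic point of $\ell_{a,b}$. Hence
$$m_j(a,b)=\operatorname{ord}_t\Delta_j\big(\Phi(h^{(n)}(\kappa+t))\big),\qquad j=4,w.\tag{7}$$

We evaluate Proposition 3 modulo $q^{w+1}$. Only solutions of (4) with $mr\le w$ matter. Equation (4) forces $a\mid m$. Since $(\rho,\alpha)\le2n-3$ and $n$ is large, in fact $m=a$.

It follows that $(\rho,\alpha)=2n-1-b-r>n-1$. Thus
$$\alpha=\epsilon_{u+1}+\epsilon_{v+1},\qquad 0\le u<v,\qquad r=u+v+1-b>0.$$
The vector $\rho+r\alpha$ is obtained from $\rho$ by the replacements
$$n-1-u\ \mapsto\ n+v-b,\qquad n-1-v\ \mapsto\ n+u-b.$$
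The term $\Theta_{r\alpha}$ vanishes if two entries coincide. Otherwise, sorting the entries gives $\Theta_{r\alpha}=\pm\Theta_\nu$ for a partition $\nu$ of $2r$. There are two cases.

- **Case $u\ge b$.** Put $x=u-b$ and $y=v-b$. Then $r=b+1+x+y$ and $\nu=(y,x\,|\,b+y,b+x)$. The sign is $(-1)^{u+v-1}=(-1)^{x+y+1}$.
- **Case $u<b$.** The entry $n+u-b$ must take the vacated value $n-1-u$, so $b=2u+1$. By (2), both $a$ and $b$ are then odd. The other new entry exceeds both vacated values, so it must be at least $n$. Thus $y=v-b\ge0$. We get $r=(b+1+2y)/2$ and $\nu=(y\,|\,b+y)$. The sign is $(-1)^{v+1}=(-1)^y$.

For a fixed partition $\nu$ and large $n$, the roots $\epsilon_i+\epsilon_j$ contribute $1$ to $\Theta_\nu/\Theta_0$ modulo $q^{w+1}$. By the hook-content formula [M, I.3, Example 1], the roots $\epsilon_i-\epsilon_j$ contribute $\prod_{\square\in\nu}(1-q^{\mathrm{hook}(\square)})^{-1}$. Moreover, $\Theta_0\equiv\chi$ and
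$$\frac{(\nu,\nu)}2=\frac{|\nu|}2+\sum_i(i-1)\nu'_i,$$
where $\nu'$ is the conjugate partition. Therefore
$$q^{ar}\Theta_\nu\equiv\chi(q)\,q^{(a+1)r}S_{\nu'}\pmod{q^{w+1}}.$$

Summing over the two cases gives
$$\sum_jd_j(C)q^j\equiv\chi(q)M_{a,b}(q)\pmod{q^{w+1}}.$$
In particular, $d_4(C)=1$ for $\{a,b\}=\{3,1\}$, and $d_4(C)=0$ for every other pair. By (F1) and (7), this is hypothesis 2 of Lemma 1. Hypothesis 1 follows from Lemma 2. Lemma 1 and (7) now give $m_w(a,b)=d_w(C)$. ∎

**Example.** For the Virasoro curve, $\chi M_{3,1}=q^4+q^5+3q^6+4q^7+9q^8+\cdots$. In these weights, the coefficients count the PBW monomials containing a generator other than $L$.

## 6. Proof of Theorem B

Linshaw [L1] reduced the conjecture to the nonvanishing of one coefficient in the first determinantal relation. We compute that coefficient by means of an explicit linear functional.

### Setup

Identify $\mathcal H(N)$ with the polynomial ring in the variables $y_a^\mu=\partial^{a-1}\alpha^\mu$, where $a\ge1$ and $1\le\mu\le N$. Put $\omega_{ab}=\sum_\mu y_a^\mu y_b^\mu$, which has weight $a+b$.

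By Weyl's fundamental theorems [W], the map $x_{ab}\mapsto\omega_{ab}$ identifies the vector space $V=\mathcal H(N)^{O(N)}$ with $R/I$. Here $R=\mathbb C[x_{ab}]$ with $x_{ab}=x_{ba}$, and $I$ is generated by the minors of size $M=N+1$. The ideal $I$ begins in weight $M(M+1)$, with the element $\det(x_{ab})_{1\le a,b\le M}$.

A linear substitution in the lower indices of the $y_a$ induces a derivation of $R$ that preserves $I$. We use the following three:
$$\partial:\ y_i\mapsto y_{i+1},\qquad \xi:\ y_i\mapsto(i+1)y_{i+2},$$
$$D_{ab}:\ y_i\mapsto\Big(\frac{(-1)^a}{a+i}+\frac{(-1)^b}{b+i}\Big)y_{a+b+i}.$$
The field of $y_a^\mu$ is
$$\sum_{j\ge0}\frac{z^j}{j!}\,y^\mu_{a+j}+(-1)^{a-1}\sum_{i\ge1}(a+i-1)!\,z^{-a-i}\frac{\partial}{\partial y_i^\mu}.$$
Taking the constant term of the normally ordered product of two such fields gives
$$(\omega_{ab})_{(-1)}f=\omega_{ab}f-D_{ab}f.\tag{8}$$

Let $R_+$ be the ideal of polynomials without constant term. Let $B\subset R_+$ be the span of all $\partial x_{ab}$ and all $x_{ab}f-D_{ab}f$ with $f\in R_+$.

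Modulo $B$, every element of $R_+$ is linear, and $x_{a+1,b}\equiv-x_{a,b+1}$. Hence $R_w/B_w$ is spanned by $x_{1,w-1}$ for even $w>0$, and is zero for odd $w$.

### A functional vanishing on $B$

Put $K_{ij}=(-1)^i/(i+j)$. Define $\varphi:R_+\to\mathbb C$ by
$$\varphi(x_{a_1b_1}\cdots x_{a_rb_r})=\sum K_{b_1a_2}K_{b_2a_3}\cdots K_{b_ra_1}.$$
The sum runs over the $(r-1)!$ cyclic orders of the factors and the $2^r$ ways to order the two indices within the factors. Equivalently, for a symmetric matrix $X$ with commuting entries,
$$\varphi\Big(\big(\tfrac12\textstyle\sum_{a,b}X_{ab}x_{ab}\big)^r\Big)=(r-1)!\,\operatorname{tr}\big((XK)^r\big).\tag{9}$$

**Lemma 5.** *For $f\in R_+$ of weight $w$,*
$$\varphi(\partial f)=0,\qquad\varphi(\xi f)=w\,\varphi(f),\qquad\varphi(x_{ab}f)=\varphi(D_{ab}f).$$

*Proof.* In each term of the sum defining $\varphi$, every index position belongs to exactly one link $K_{ij}$. So a derivation acts link by link. The first two identities follow from
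$$K_{i+1,j}+K_{i,j+1}=0,\qquad (i+1)K_{i+2,j}+(j+1)K_{i,j+2}=(i+j)K_{ij}.$$

Each term for $x_{ab}f$ arises exactly once by inserting $x_{ab}$, in one of its two orientations, into a link of a term for $f$. The third identity therefore reduces to
$$\begin{aligned}K_{ia}K_{bj}+K_{ib}K_{aj}={}&\Big(\frac{(-1)^a}{a+i}+\frac{(-1)^b}{b+i}\Big)K_{a+b+i,\,j}\\&+\Big(\frac{(-1)^a}{a+j}+\frac{(-1)^b}{b+j}\Big)K_{i,\,a+b+j}.\end{aligned}$$
Both sides equal
$$\frac{(-1)^{i+b}}{(a+i)(b+j)}+\frac{(-1)^{i+a}}{(b+i)(a+j)}.\qquad∎$$

For even $w>0$ we have $\varphi(x_{1,w-1})=-2/w\neq0$. Thus
$$B_w=\ker\varphi|_{R_w}\qquad(w>0\text{ even}).\tag{10}$$

### The value on the determinant

From now on, $K$ denotes the $M\times M$ matrix $(K_{ij})_{1\le i,j\le M}$.

**Lemma 6.** *The matrix $K$ is invertible, and*
$$\varphi\big(\det(x_{ab})_{a,b\le M}\big)=(-1)^{M-1}(M-1)!\,\det K\,\big(M+2-\operatorname{tr}(K^{-1}K^{\mathsf T})\big).$$
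*This number is nonzero for $M\ge2$.*

*Proof.* Let $\eta,\theta$ be columns of $M$ Grassmann variables. Let $\int$ extract the top coefficient, normalized so that $\int(\eta^{\mathsf T}Y\theta)^M=M!\det Y$. Applying (9) to the symmetric matrix $X=\eta\theta^{\mathsf T}-\theta\eta^{\mathsf T}$ gives
$$M\,\varphi(\det)=\int\operatorname{tr}\big((XK)^M\big).$$

Write $K=K_++K_-$ with $K_+$ symmetric and $K_-$ skew. Put
$$\zeta=\eta^{\mathsf T}K_+\theta,\quad\alpha=\eta^{\mathsf T}K_-\theta,\quad\beta=\theta^{\mathsf T}K_-\theta,\quad\gamma=\eta^{\mathsf T}K_-\eta,\quad\delta=\alpha^2-\beta\gamma.$$
Factor $X=(\eta\ \ \theta)\binom{\theta^{\mathsf T}}{-\eta^{\mathsf T}}$ and move the first, odd, factor around the trace. This gives
$$\operatorname{tr}\big((XK)^M\big)=-\operatorname{tr}\begin{pmatrix}\alpha-\zeta&\beta\\-\gamma&-\alpha-\zeta\end{pmatrix}^{M}=2(-1)^{M-1}\sum_j\binom M{2j}\zeta^{M-2j}\delta^j.$$

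Let $d$ be the even derivation with $d\eta=\theta$ and $d\theta=0$. Then $\int\circ\,d=0$. Also $d\alpha=\beta$, $d\gamma=2\alpha$, and $d$ kills $\zeta,\beta,\delta$. Hence
$$d(\gamma\alpha^{2i-1})=(2i+1)\alpha^{2i}-(2i-1)\alpha^{2i-2}\delta.$$
Multiply by $\zeta^{M-2j}\delta^{j-i}$, integrate, and sum over $i=1,\dots,j$. The sum telescopes to
$$\int\zeta^{M-2j}\delta^j=(2j+1)\int\zeta^{M-2j}\alpha^{2j}.$$

The polynomial $g(t)=\det(K_++tK_-)$ is even, and $M!\,g(t)=\int(\zeta+t\alpha)^M$. Consequently
$$\varphi(\det)=2(-1)^{M-1}(M-1)!\,\big(g(1)+g'(1)\big).$$

Now $K=\operatorname{diag}((-1)^i)\,H$, where $H_{ij}=1/(i+j)$ is a Cauchy matrix. Its inverse is
$$(H^{-1})_{ij}=\frac{(-1)^{i+j}u_iu_j}{i+j},\qquad u_i=\frac{(M+i)!}{i!\,(i-1)!\,(M-i)!}.$$
So $K$ is invertible, and
$$g(1)=\det K,\qquad g'(1)=\tfrac12\det K\,\big(M-\operatorname{tr}(K^{-1}K^{\mathsf T})\big).$$
This proves the formula. Finally, for $M\ge2$,
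$$\operatorname{tr}(K^{-1}K^{\mathsf T})=\sum_{i,j}\frac{u_iu_j}{(i+j)^2}\ \ge\ \frac{u_1^2}4=\frac{M^2(M+1)^2}4>M+2.\qquad∎$$

### Conclusion

By Lemmas 5 and 6, $\varphi$ is nonzero on $\xi^j(\det)\in I$ for every $j\ge0$. By (10), $R_w=B_w+I_w$ for every even $w\ge M(M+1)$. The same equality holds for every odd $w$.

By (8), in each of these weights $V$ is spanned by derivatives and normally ordered products of elements of smaller weight. By induction on the weight, $V$ is strongly generated by
$$\omega_{1,w-1},\qquad w=2,4,\dots,M(M+1)-2=N^2+3N.$$

Suppose one of these generators, of weight $w$, were a normally ordered polynomial in the others and their derivatives. Then (8) would give $x_{1,w-1}\in B_w+I_w$. But $I_w=0$ for $w<M(M+1)$, so this contradicts (10). The generating set is therefore minimal. ∎
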